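\documentclass[11pt]{amsart}
\usepackage{amssymb}
\usepackage[margin=1.1in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\MM}{\mathfrak{M}}
\newcommand{\EE}{\mathcal{E}}
\newcommand{\FF}{\mathcal{F}}
\newcommand{\KK}{\mathcal{K}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\dbar}{\bar\partial}
\newcommand{\Hod}{\mathrm{Hod}}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\Char}{Char}
\DeclareMathOperator{\sd}{sd}
\DeclareMathOperator{\FM}{FM}
\DeclareMathOperator{\ch}{ch}

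\begin{document}

\title[Factorization in half the rank]{Non-rigid representations of
projective fundamental groups: factorization in half the rank}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the positive-dimensional components of the $\SL_n(\C)$ character
variety of a projective manifold which contain a Zariski dense
representation. By a theorem of Zuo, their members come from a variety of
dimension at most $n-1$. We show that they come from a variety of
dimension at most $n/2$, unless the normalized component is an algebraic
torus whose points are the Fourier--Mellin transforms of one perverse
sheaf. This exception occurs for every $n\ge5$, but never for a component
containing a unitary representation. In particular, the bound $n/2$ holds
for all Zariski dense representations near the origin.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

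\section{Introduction and statement of results}

\subsection{Representation varieties and maps to curves}

Let $X$ be a connected, smooth, complex projective variety with
fundamental group $\pi$. In low rank, families of representations of $\pi$
are explained by maps to curves. Simpson \cite{Si91} proved that a
non-rigid Zariski dense representation into $\SL_2(\C)$ factors
projectively through an orbicurve, and Corlette and Simpson \cite{CS}
classified the rank two representations in the quasi-projective setting.

Papadima and Suciu \cite{PS} determined the irreducible components of the
germ of $\Hom(\pi,\SL_2(\C))$ at the trivial representation, and of its
first jump locus. Their result covers projective manifolds and several
classes of open ones. Apart from the abelian component, each component is
pulled back along a pencil onto a curve. Tran \cite{Tr} recently described
the rank two jump loci globally. Papadima and Suciu also showed that their
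decomposition can fail for $\SL_n(\C)$ when $n\ge3$. The question is then
what replaces curves in higher rank.

\subsection{Shafarevich dimension}

Let $\MM$ be the reduced $\SL_n(\C)$ character variety of $X$, with
$n\ge2$. We view its points as semisimple local systems $V$. Call $V$
\emph{dense} if its monodromy group is Zariski dense in $\SL_n(\C)$.

Say that $V$ \emph{factors through} a dominant rational map
$f\colon X\dashrightarrow Y$ with connected fibers if, after resolving
$f$, it has scalar monodromy on the general fiber. For dense $V$, the
least possible $\dim Y$ is the \emph{Shafarevich dimension} $\sd(V)$. It
is the dimension of the reduction of $X$ constructed by Campana \cite{Ca}
and Koll\'ar \cite{Ko95}.

Zuo \cite{Zu} proved that a non-rigid dense $V$ satisfies $\sd(V)\le n-1$.
This is the best general bound we know of; see \cite{Ey,CCE} for later
developments, and \cite{LS} for rigid local systems of rank three.

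\subsection{The main dichotomy}

Our main result halves this bound and identifies the exceptions. For an
abelian variety $T$, put $\Char(T)=\Hom(\pi_1(T),\C^\times)$, and let $p$
and $q$ be the projections of $X\times T$ onto $X$ and $T$.

\begin{theorem}\label{thm:main}
Let $M$ be a positive-dimensional irreducible component of $\MM$ which
contains a dense local system. Then at least one of the following holds.
\begin{enumerate}
\item\label{m1} All members of $M$ factor through one map
$X\dashrightarrow Y$ with $\dim Y\le n/2$.
\item\label{m2} There are an abelian variety $T$, a simple perverse sheaf
$\KK$ on $X\times T$, and a finite surjective morphism $\Char(T)\to M$,
$L\mapsto V_L$, such that
\[
V_L[\dim X]\cong Rp_*(\KK\otimes q^*L)\qquad\text{for general $L$.}
\]
The normalization of $M$ is a quotient of $\Char(T)$ by a finite subgroup,
hence an algebraic torus. The normalization of the corresponding space of
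Higgs bundles is the cotangent bundle of an abelian variety.
\end{enumerate}
\end{theorem}

Thus, above dimension $n/2$, every deformation of a dense local system
comes from varying a rank one local system on an abelian variety. The
theorem will be proved in \S\ref{subsec:pfmain}.

\subsection{Germs at the origin}

The second alternative is not needed near the unitary locus.

\begin{theorem}\label{thm:unitary}
If the component $M$ from Theorem \ref{thm:main} contains a unitary local
system, possibly reducible, then alternative \eqref{m1} holds.
\end{theorem}

For dense representations, this gives an analogue in every rank of the
factorization found in \cite{PS}. Both statements will be proved in
\S\ref{subsec:unitary}.

\begin{corollary}\label{cor:germ}
There are finitely many maps $f\colon X\dashrightarrow Y_f$ with
$\dim Y_f\le n/2$, and a neighborhood of $1$ in $\Hom(\pi,\SL_n(\C))$, such
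that every dense $\rho$ in this neighborhood is trivial on the general
fiber of some $f$. If $n=3$, each $f$ is a morphism onto a curve of genus
at least two, and $\rho$ is pulled back from $\pi_1(Y_f)$.
\end{corollary}

Projectivity matters here. The Lauricella systems of rank $n$ have \'etale
period maps on an arrangement complement of dimension $n-1$ \cite{DM}, and
their characters accumulate at the trivial one.

\subsection{The exceptional components}

The next result, proved in Section \ref{sect:ex}, shows that alternative
\eqref{m2} cannot be dropped.

\begin{theorem}\label{thm:ex}
For every $n\ge5$ there is a projective manifold of dimension $n-2$
carrying a non-rigid dense local system $V$ of rank $n$ with
$\sd(V)=n-2>n/2$.
\end{theorem}

We do not determine which sheaves $\KK$ arise, and we do not prove that
the number $n/2$ is optimal for $n\ge4$.

\subsection{Outline and sources}

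We first show that the Hitchin map of $M$ is an equidimensional Lagrangian
fibration (Section \ref{sect:hodge}). Hence every Hitchin fiber contains
local systems that are generic in $M$. Their Shafarevich dimension is at
most the rank of the eigenvalues of the Higgs field (Section
\ref{sect:spectral}). If a root of unity $\zeta\ne1$ fixes a non-zero point
of the Hitchin base, that rank is at most $n/2$. If there is no such point,
the base is a vector space and the fibration is a product (Section
\ref{sect:free}). A Fourier transform then produces $\KK$ (Sections
\ref{sect:univ} and \ref{sect:pf}).

Section \ref{sect:spectral} refines Zuo's theorem, and the idea of
factoring along the foliation defined by the eigenvalues is due to Simpson
and Zuo. The use of vanishing theorems on the base of a Lagrangian
fibration follows Matsushita \cite{Ma}. The abelianization in Section
\ref{sect:univ} goes back to Hitchin \cite{Hi}. Subvarieties compatible
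with non-abelian Hodge theory are also studied in \cite{Tr,Lam}.

Throughout, \emph{general} means outside countably many proper closed
subvarieties.

\section{Hodge subvarieties}\label{sect:hodge}

\subsection{Background}\label{subsec:back}

We use the following facts from \cite{Si92,Si94}. A harmonic metric splits
the flat connection of $V\in\MM$ as $D=\partial+\dbar+\theta+\theta^*$, and
defines a polystable Higgs bundle $(E,\theta)$. This gives a homeomorphism
from $\MM$ (the \emph{Betti} structure) onto a quasi-projective moduli
space (the \emph{Dolbeault} structure). It respects irreducibility,
pull-backs, tensor operations and $H^0$. In the Dolbeault structure,
$\C^\times$ acts by scaling $\theta$, and the Hitchin map $h$, given by the
characteristic polynomial of $\theta$, is proper.

The moduli space $\MM_{\Hod}\to\C$ of $\lambda$-connections has the
Dolbeault space as its fiber over $0$. Its fiber over $1$ is analytically
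isomorphic to the Betti space. It is homeomorphic to $\MM\times\C$ and is
\'etale locally a product over $\C$. Each of its points has a limit under
scaling by $t\to0$ \cite[\S\S4, 9, 10]{Si97}.

Let $C\subset X$ be a general complete intersection curve. By the
Lefschetz theorem, restriction to $C$ is injective and proper on $\MM$,
and is an embedding on the irreducible locus. It induces a finite map on
$h(\MM)$. The moduli space of stable Higgs bundles on $C$ is
hyperk\"ahler. Its tangent vectors are the harmonic $\End E$-valued forms
$\psi=a+\varphi$, with $a$ of type $(0,1)$ and $\varphi$ of type $(1,0)$,
and its metric is the $L^2$ metric. Set
\[
\Omega(\psi_1,\psi_2)=\int_C\Tr(\psi_1\wedge\psi_2),\qquad
\tau(\psi)=\int_C\Tr(a\wedge\theta).
\]
Both forms have weight one under $\C^\times$, and
$d\tau(\psi_2,\psi_1)=\Omega(\psi_1,\psi_2)$. A submanifold that is complex
in both structures is hyperk\"ahler.

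\subsection{The Hitchin map of a Hodge subvariety}

Call a subset of $\MM$ \emph{Hodge} if it is $\C^\times$-invariant and
Zariski closed in both structures. A homeomorphism of complex varieties
preserves irreducible components \cite[Lemma A.8]{GL}. So the components
of a Hodge subset are Hodge; we call them \emph{Hodge subvarieties}.

\begin{proposition}\label{prop:lagr}
Let $W$ be a Hodge subvariety of dimension $d$. Then $h(W)$ has dimension
$d/2$, and all fibers of $h|_W$ have pure dimension $d/2$.
\end{proposition}

\begin{proof}
Let $N=W\cap h^{-1}(0)$. By scaling, $N$ has arbitrarily small
neighborhoods that are deformation retracts of $W$, so
$H^*(W)\cong H^*(N)$. Since $N$ is projective and $W$ is affine in the
Betti structure, $2\dim N\le d$. By scaling and semicontinuity, every
fiber has dimension at most $d/2$. It remains to show that
$\dim h(W)\le d/2$.

Near a general point $w=(E,\theta)$, and along its orbit, the ranks and
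multiplicities of the irreducible summands are constant. Taking these
summands identifies $W$ locally with a hyperk\"ahler submanifold of a
product of moduli spaces of stable Higgs bundles on $C$.

Choose a coordinate disc in $C$ on which the distinct eigenvalues $u_i(z)$
of $\theta(\partial_z)$ do not meet. Let $m_i$ be their multiplicities and
$P_i$ the projections onto the generalized eigenspaces. The $u_i(z)$ are
local holomorphic functions of weight one on $W$, and
\begin{equation}\label{eq:du}
du_i(z)(a+\varphi)=\Tr\bigl(P_i\,\varphi(\partial_z)\bigr)/m_i .
\end{equation}
By Simpson's main estimate \cite[Prop.~2.1]{Mo}, the norm of $t\theta$ in
the harmonic metric of $(E,t\theta)$ is $O(t)$ for $t\ge1$. Each $P_i$ is a
fixed polynomial in $\theta(\partial_z)$, so its norm is bounded
independently of $t$. The left side of \eqref{eq:du} is holomorphic in
$z$. By the mean value inequality, $du_i(z)$ therefore has bounded norm at
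the points $t\cdot w$, $t\ge1$.

The Poisson tensor of a hyperk\"ahler manifold has constant norm. Hence
the brackets $\{u_i(z),u_j(z')\}$ are bounded along this ray. They have
weight $1+1-1=1$, so they vanish. Thus the components of $h$ Poisson
commute on $W$, and $\dim h(W)\le d/2$.
\end{proof}

\subsection{Generic points}

From now on $M$ is as in Theorem \ref{thm:main}, and $\dim M=2k$. Let
$M^\circ$ be the set of its smooth irreducible points. It is the same set
in both structures, because the correspondence is real analytic on the
irreducible locus of $C$. Hence $M\setminus M^\circ$ is Hodge.

A local system $V$ is dense if and only if its monodromy is infinite and
the trace-free part of $\End V$ is irreducible. The local systems
factoring through a given $f$ form a Hodge subset $\MM_f$. This subset
depends only on the image in $\pi$ of the fundamental group of the fiber,
so there are countably many such subsets.

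Call $V\in M$ \emph{generic} if it is dense, and lies in $\MM_f$ only when
$M\subseteq\MM_f$. The non-generic points form a countable union of proper
Hodge subvarieties of $M$.

Let $M^\nu$ be the normalization of $M$ in the Dolbeault structure, and let
$B=\operatorname{Spec}\OO(M^\nu)$. Then $B$ is a normal affine cone of
dimension $k$, finite over $h(M)$; let $0$ be its vertex. We also write
$h$ for the proper map $M^\nu\to B$.

\begin{corollary}\label{cor:fibers}
The complement of $M^\circ$ in $M^\nu$ has codimension at least two. Every
fiber of $h$ contains generic points of $M^\circ$. A general fiber consists
of such points, and is a Lagrangian abelian variety.
\end{corollary}

\begin{proof}
By Proposition \ref{prop:lagr}, a proper Hodge subvariety of $M$ has
dimension at most $2k-2$, and its Hitchin image and fibers have dimension
less than $k$. A general fiber of $h$ is therefore smooth and Lagrangian,
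and Hamiltonian vector fields trivialize its tangent bundle.
\end{proof}

\section{Eigenvalues and Shafarevich dimension}\label{sect:spectral}

The eigenvalues $\alpha_i$ of $\theta$ are holomorphic one-forms on a
smooth, generically finite cover of $X$. The \emph{spectral rank} is the
dimension of their span at a general point.

\begin{proposition}\label{prop:spectral}
If $V$ is dense and has spectral rank $s\ge1$, then $\sd(V)\le s$.
\end{proposition}

By \cite{Ca,Ko95}, we have $\sd(V)\le s$ exactly when a general point lies
on a subvariety of codimension at most $s$ whose resolution has finite
monodromy. This condition is unaffected by generically finite covers. So
we may assume that the $\alpha_i$ are defined on $X$. They are closed, and
define a foliation $\FF$ of codimension $s$. We argue by induction on
$\dim X$, and may assume that $\dim X>s$.

\subsection{Foliations with a first integral}

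Suppose that $\FF$ has a non-constant rational first integral. After
blowing up, it gives a fibration $f$ over a curve. The general fiber $F$
has spectral rank $s-1$. The image of $\pi_1(F)$ is normal in $\pi$, so
$V|_F$ is scalar or dense.

In the first case $\sd(V)\le1$. In the second case, if $s\ge2$, we conclude
by induction. If $s=1$, then $\alpha_i=u_i\,df$ near $F$, with $u_i$
constant on $F$. These constants are not all equal, since $\theta$ is
trace-free. The generalized eigenspaces then split $(E,\theta)|_F$, so
$V|_F$ is not dense.

It remains to derive a contradiction when $\FF$ has no non-constant
rational first integral.

\subsection{Vanishing along the leaves}

Choose $\alpha_1,\dots,\alpha_s$ with
$w=\alpha_1\wedge\dots\wedge\alpha_s\ne0$, and put $X'=\{w\ne0\}$. Every
$\alpha_i$ is a combination of these forms with rational coefficients. As
the forms are closed, the coefficients are first integrals, hence
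constants. So distinct eigenvalues satisfy
$|\alpha_i-\alpha_j|\ge c|w|$ for some $c>0$.

The generalized eigenprojections of $\theta$ are therefore holomorphic on
$X'$. They are also \emph{moderate}: they and all their derivatives are
bounded by powers of $1/|w|$. Fix one of them, $P$. It is not scalar.

\begin{lemma}\label{lem:liouville}
Let $g\ge0$ be smooth on $X'$ and bounded by a power of $1/|w|$. Suppose
that $g_{v\bar v}\ge0$ and $|g_v|^2\le g\,g_{v\bar v}$ for all $v$ tangent
to $\FF$. Then $g_{v\bar v}=0$ for all such $v$.
\end{lemma}

\begin{proof}
The function $u=\log(1+g)$ satisfies
$u_{v\bar v}\ge g_{v\bar v}/(1+g)^2$. For a K\"ahler form $\omega$, let
$\Theta=i^{s^2}w\wedge\bar w\wedge\omega^{\dim X-s-1}$. This form is
closed, and $\Theta\wedge dd^cu$ is a positive multiple of the leafwise
Laplacian of $u$.

Let $\chi_\epsilon=\chi(|w|^2/\epsilon^2)$ be a cut-off which is $0$ for
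$|w|\le\epsilon$ and $1$ for $|w|\ge2\epsilon$. Where it is not locally
constant, $dd^c\chi_\epsilon=O(\epsilon^{-2})$ and $\Theta=O(\epsilon^2)$.
Hence
\[
\int\chi_\epsilon\,\Theta\wedge dd^cu=\int u\,\Theta\wedge dd^c\chi_\epsilon
=O\Bigl(\int_{|w|\le2\epsilon}u\Bigr).
\]
This tends to $0$, because $\log|w|$ is integrable. So the leafwise
Laplacian of $u$ vanishes.
\end{proof}

\begin{lemma}\label{lem:leaf}
The Higgs field vanishes along $\FF$.
\end{lemma}

\begin{proof}
We work in the harmonic bundle $\End E$. Since $(\dbar+\theta)P=0$, the
function $g=|P|^2$ satisfies
\[
g_v=\langle\partial_vP,P\rangle,\qquad
g_{v\bar v}=|\partial_vP|^2+|\theta_v^*P|^2 .
\]
By Lemma \ref{lem:liouville}, $P$ is $D$-parallel along the leaves.

In a local flat frame, $P$ is thus a real analytic function of the
transverse coordinates $t_j=\int\alpha_j$, $j\le s$. These coordinates are
well defined up to translation. So all the derivatives $\sigma$ of $P$ in
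$t$ and $\bar t$ are global, moderate, leafwise parallel sections of
$\End E$ over $X'$. By analytic continuation, their span at a point is the
span of all the values of $P$ on the universal cover of $X'$. This space
is monodromy invariant and contains a non-scalar matrix. Hence it contains
$\mathfrak{sl}_n$.

For such a section $\sigma$, the function $g=|\sigma|^2$ satisfies, along
the leaves,
\[
g_v=-2\langle\theta_v\sigma,\sigma\rangle,\qquad
g_{v\bar v}=2|\theta_v\sigma|^2+2|\theta_v^*\sigma|^2 .
\]
By Lemma \ref{lem:liouville} again, $\theta_v$ commutes with every
$\sigma$. Therefore $\theta_v=0$.
\end{proof}

\subsection{Recurrence}

\begin{proof}[End of proof of Proposition \ref{prop:spectral}]
Let $\Delta\subset X'$ be a small ball transverse to $\FF$, with coordinate
$t\in\C^s$. Suppose that no leaf meets $\Delta$ twice. By Fubini's theorem,
the integral over $\Delta$ of the volumes of the leaves is at most a
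constant times $\int_X\Theta\wedge\omega$. So almost all these leaves have
finite volume. Such leaves are closed in $X'$, and have algebraic closure
by Bishop's theorem. Chow varieties have countably many components, so one
algebraic family of leaves covers a dense subset of $X$. This yields a
rational first integral, which we have excluded.

Shrinking $\Delta$, we obtain points $t_m\to0$ and non-zero vectors
$c_m\to0$ such that $t_m$ and $t_m+c_m$ lie on one leaf. Let
$\Phi\colon\widetilde X\to\SL_n(\C)/\mathrm{SU}(n)$ be the harmonic map. By
Lemma \ref{lem:leaf} it is constant on leaves. Holonomy and analytic
continuation give monodromy elements $g_m$ with
\begin{equation}\label{eq:rec}
\Phi(t+c_m)=g_m\Phi(t)
\end{equation}
on a fixed ball. The $g_m$ are bounded, and their limit points fix the
image of $\Phi$ pointwise. The group of all elements with this property is
compact and is normalized by the monodromy, so it is central. After
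passing to a subsequence and multiplying by central elements,
$g_m=\exp\xi_m$ with $\xi_m\to0$.

Let $\mathfrak s$ be the real vector space of pairs
$(\xi,c)\in\mathfrak{sl}_n\times\C^s$ such that the transverse derivative
$\partial_c\Phi$ equals $\xi\cdot\Phi$. By analyticity, this identity holds
everywhere once it holds on the ball. So the monodromy preserves
$\mathfrak s$, acting trivially on $c$. We have just seen that
$(\xi,0)\in\mathfrak s$ forces $\xi=0$. Hence for every
$(\xi,c)\in\mathfrak s$ the element $\xi$ is monodromy invariant, and so is
zero.

By \eqref{eq:rec}, the limits of the unit vectors in the directions
$(\xi_m,c_m)$ lie in $\mathfrak s$. Thus, along a subsequence,
$c_m/|c_m|\to c$ with $\partial_c\Phi=0$. This means that
$\theta(c)+\theta(c)^*=0$.

The Higgs bundle $(E,i\theta)$ is also dense, and has the same foliation
and harmonic metric. The same argument along a further subsequence gives
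$\theta(c)-\theta(c)^*=0$. So $\theta(c)=0$. Taking eigenvalues, we get
$\alpha_j(c)=0$ for all $j$, hence $c=0$, a contradiction.
\end{proof}

\begin{corollary}\label{cor:free}
If alternative \eqref{m1} of Theorem \ref{thm:main} fails, then
$\C^\times$ acts freely on $B\setminus\{0\}$.
\end{corollary}

\begin{proof}
Suppose that $\zeta\ne1$ fixes $b\ne0$. By Corollary \ref{cor:fibers},
there is a generic $V$ with $h(V)=b$. Its eigenvalues are not all zero, and
multiplication by $\zeta$ permutes them. So a line containing a non-zero
eigenvalue contains at least two, and the spectral rank lies between $1$
and $n/2$. By Proposition \ref{prop:spectral}, $V$ factors through a map
$f$ whose target has dimension at most $n/2$. As $V$ is generic,
$M\subseteq\MM_f$.
\end{proof}

\section{Hitchin bases with a free action}\label{sect:free}

In Sections \ref{sect:free} and \ref{sect:univ}, and in
\S\ref{subsec:fourier}, we assume that $\C^\times$ acts freely on
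$B\setminus\{0\}$. Let $R_j$ be the weight $j$ part of $\OO(B)$.

\subsection{The base}

\begin{lemma}\label{lem:base}
The cone $B$ is the vector space $R_1^*$, with the scalar action.
\end{lemma}

\begin{proof}
This is clear for $k=1$, so let $k\ge2$. By freeness,
$Z=(B\setminus\{0\})/\C^\times$ is a normal projective variety of dimension
$k-1$ with an ample \emph{line bundle} $\OO(1)$, and $H^0(Z,\OO(j))=R_j$.
The quotient $Q=h^{-1}(B\setminus\{0\})/\C^\times$ is projective over $Z$.
Let $Q'$ be a resolution of $Q$, and let $r\colon Q'\to Z$ be the induced
map.

We claim that $\Omega$ extends to any resolution $M'$ of $M^\nu$. The
moduli space is a good quotient of a parameter space of semistable Higgs
bundles. So there is a surjective morphism onto $M'$ from a smooth variety
which carries a corresponding family. On that variety $\tau$ is regular,
being the pairing of $\theta$ with the Kodaira--Spencer class of $E$. Hence
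$\tau$ and $d\tau$ have no poles on $M'$.

The form $\Omega^k$ has weight $k$, and vanishes nowhere on $M^\circ$,
whose complement has codimension at least two. So the holomorphic top
forms on $M'$ over an open subset of $B$ are exactly the products of
$\Omega^k$ with functions on that subset. Taking weight zero parts gives
$r_*\omega_{Q'}=\OO(-k)$.

Koll\'ar's vanishing theorem \cite[Thm.~2.1]{Ko86} says that
$r_*\omega_{Q'}$ has no higher cohomology after twisting by an ample line
bundle. Thus
\[
H^i(Z,\OO(j))=0\qquad(i>0,\ j>-k).
\]
The polynomial $\chi(\OO(j))$ therefore vanishes at $-1,\dots,-(k-1)$ and
equals $1$ at $0$. So it is $\binom{j+k-1}{k-1}$. Hence $\OO(1)$ has degree
one and $k$ independent sections. By the theorem of Kobayashi and Ochiai
\cite[Thm.~1.1]{KO}, $(Z,\OO(1))$ is $\mathbb P^{k-1}$ with its hyperplane
bundle.
\end{proof}

\subsection{The total space}

\begin{proposition}\label{prop:product}
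There is an abelian variety $A$ with $\Lie A=R_1$ and an isomorphism
$M^\nu\cong A\times B=T^*A$. Here $\C^\times$ acts on the second factor,
and the translation field given by $f\in R_1$ is the Hamiltonian field of
$f$.
\end{proposition}

\begin{proof}
The Hamiltonian fields of the functions in $R_1$ extend from $M^\circ$ to
the normal variety $M^\nu$. They commute, are tangent to the fibers of $h$,
and have weight zero. So they extend to the projective compactification
\[
\overline M=\bigl((M^\nu\times\C)\setminus(h^{-1}(0)\times\{0\})\bigr)/\C^\times;
\]
see \cite[\S11]{Si97} and \cite{dC}. Let $A$ be the Zariski closure of
their flows in $\operatorname{Aut}^0(\overline M)$. This connected
commutative group preserves $M^\nu$ and $h$, commutes with $\C^\times$, and
is transitive on general fibers.

A connected linear group acts trivially on an abelian variety, so $A$ has
no linear part and is itself an abelian variety. It has only countably
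many closed subgroups. So the kernel of its action on a general fiber does
not depend on the fiber, and is therefore trivial. Thus $\dim A=k$ and
$\Lie A=R_1$. Stabilizers of a faithful action are linear, hence finite
here.

Choose $x\in M^\circ\cap h^{-1}(0)$. The orbit $A\cdot x$ is a component of
$h^{-1}(0)$, so $\C^\times$ preserves it. As the orbit is an abelian
variety, $\C^\times$ fixes it pointwise. The Hamiltonian fields are
independent at $x$, so $dh_x$ is surjective. The weights on the tangent
space at $x$ are thus $0$ and $1$, each with multiplicity $k$.

By Bia\l ynicki-Birula's theorem \cite{BB}, $h$ maps the attracting set of
$x$ isomorphically onto $B$. The resulting map $A\times B\to M^\nu$ is
finite and birational, hence an isomorphism.
\end{proof}

\subsection{The space of $\lambda$-connections}

Let $H$ be the normalization of the component of $\MM_{\Hod}$ corresponding
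to $M\times\C$, and let $H_\lambda$ be its fibers. By the facts in
\S\ref{subsec:back}, $H$ is smooth and $H_0=A\times B$. Every point flows to
$A\times\{0\}$, along which all normal weights are $1$. By \cite{BB}, $H$ is
a vector bundle over $A$, and there is an exact sequence
\begin{equation}\label{eq:ext}
0\longrightarrow B\otimes\OO_A\longrightarrow H
\xrightarrow{\ \lambda\ }\OO_A\longrightarrow0 .
\end{equation}
Its class is represented by $\dbar$ of any smooth section of $H_1\to A$. We
write the constant representative as a linear map
$\kappa\colon\overline{\Lie A}\to B$.

\begin{lemma}\label{lem:kappa}
The map $\kappa$ is an isomorphism. Hence $H$ is the moduli space of rank
one $\lambda$-connections on $T=\Pic^0(A)$, and $H_1$ is analytically
isomorphic to $\Char(T)$.
\end{lemma}

\begin{proof}
The manifold $H_1$ is Stein. If $\kappa$ were not surjective, $H_1$ would
be the product of a vector space and an affine bundle over $A$ of
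dimension less than $2k$. That bundle would be Stein with non-zero
cohomology in degree $2k$, which is impossible. So $H_1$ is the universal
vector extension of $A$.
\end{proof}

The irreducible locus $H^s$ has complement of codimension at least two in
$H$. By purity, the obstruction to a universal family on it comes from
$H^2(A,\mu_n)$, which is killed by an isogeny. From now on we replace $A$
by such an isogenous cover, and $H$ by its pull-back. Lemma
\ref{lem:kappa} remains true. There is then a $\C^\times$-equivariant
universal family $\EE$ on $X\times H^s$, with trivial determinant.

\section{The universal bundle along a Hitchin fiber}\label{sect:univ}

\subsection{Abelianization}

Fix the curve $C$ and a general $b\in B$, and put $A_b=A\times\{b\}$. Let
$C'\to C$ be the normalized Galois cover on which the distinct eigenvalues
$\alpha_i$ become single-valued. Let $m_i$ be their multiplicities and $P_i$
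the generalized eigenprojections. We pull everything back to $C'$ and
compute $\Omega$ and $\tau$ there; this multiplies both by the degree of
the cover.

Away from finitely many points of $C'$, the line bundle $\det(P_i\EE)$ is
defined. Extend it to $C'\times A_b$. It gives a map $A_b\to\Pic(C')$, whose
derivative we write as $\xi\mapsto a_i(\xi)$. Here $a_i(\xi)$ is an
antiholomorphic form on $C'$, independent of the extension.

For $\eta\in B$, let $\delta_\eta\alpha_i$ be the derivative of $\alpha_i$
with respect to $b$, taken over a fixed point of $C$. This form is
holomorphic on $C'$. Indeed, near a branch point write $z=z_0(b)+y^e$ and
$\alpha_i=u\,dz=dg$, with $u$ and $g$ holomorphic in $(y,b)$. The derivative
of $g$ at fixed $z$ is $\partial_\eta g-u\,\partial_\eta z_0$, which is
holomorphic. In particular, $\delta_\eta\alpha_i$ represents the
Gauss--Manin derivative of $[\alpha_i]$.

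\begin{lemma}\label{lem:pair}
For $\xi\in\Lie A$ and $\eta\in B$, we have
$\Omega(\xi,\eta)=\sum_i\int_{C'}a_i(\xi)\wedge\delta_\eta\alpha_i$.
\end{lemma}

\begin{proof}
Near a general point of $A_b$, the Higgs bundles on $C'$ have a complete
$\theta$-invariant flag varying holomorphically. Representing $\xi$ by a
form that preserves the flag, we get
$\tau(\xi)=\sum\int a_i(\xi)\wedge\alpha_i$. So for a loop $\gamma$ in $A_b$,
\[
\oint_\gamma\tau=\sum_i\int_{C'}\sigma_i(\gamma)\wedge\alpha_i,
\]
where $\sigma_i(\gamma)\in H^1(C',2\pi\sqrt{-1}\,\Z)$ has $(0,1)$-part
$\oint_\gamma a_i$. Being integral, this class is locally constant in $b$.
Differentiating in the direction $\eta$ gives
$\oint_\gamma\Omega(\cdot,\eta)=\sum\int\sigma_i(\gamma)\wedge\delta_\eta\alpha_i$.
So the two sides of the lemma are holomorphic one-forms on $A$ with the
same periods.
\end{proof}

\subsection{Variation of the harmonic metric}

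The harmonic metrics form a smooth metric on $\EE$ over $C'\times A_b$. Let
$\nabla$ be its Chern connection. For a linear coordinate $m$ on $A_b$ with
$\xi=\partial_m$, the corresponding mixed curvature is
$dm\wedge a-d\bar m\wedge a^*$, with $a$ of type $(0,1)$ on $C'$. Put
\[
\varphi=\nabla_m\theta,\qquad\psi=a+\varphi,\qquad\psi'=\varphi^*-a^* .
\]

\begin{lemma}\label{lem:harm}
The forms $\psi$ and $\psi'$ are harmonic and tangent to $M^\circ$, and
$\psi$ represents $\xi$. The $B$-valued $(0,1)$-form
$\bar\xi\mapsto dh(\psi')$ on $A_b$ is cohomologous to $\kappa$. Moreover,
\begin{equation}\label{eq:conj}
-\overline{a_i(\xi)}=m_i\,\delta_{\kappa(\bar\xi)}\alpha_i .
\end{equation}
\end{lemma}

\begin{proof}
The operators $D_\lambda=\dbar+\theta+\lambda(\partial+\theta^*)$ along $C'$
have square zero, and
\[
[\nabla_m,D_\lambda]=\psi,\qquad[\nabla_{\bar m},D_\lambda]=\lambda\psi' .
\]
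So $\psi$ and $\psi'$ are $D_\lambda$-closed for all $\lambda$, hence
harmonic. Taking $\lambda=0$ shows that $\psi$ represents $\xi$.

Taking $\lambda=1$ shows that $\psi+\psi'$ and $i(\psi-\psi')$ lie in the
Betti tangent space of $M^\circ$. Hence so do $\psi$ and $\psi'$. The same
calculation applies to every Dolbeault tangent vector of $M^\circ$. By
dimension, the two tangent spaces consist of the same harmonic forms.

The normal bundle of $A_b$ in $H$ is the extension \eqref{eq:ext}. The
derivative of $D_\lambda$ at $\lambda=0$ splits it smoothly, and $\dbar$ of
this splitting is $dh(\psi')$. This proves the second assertion.

The connection $P_i\nabla P_i$ on $P_i\EE$ is compatible with the
holomorphic structure. The $(1,1)$-part of its curvature is obtained from
that of $\nabla$ by compressing with $P_i$. Compare the induced connection
on $\det(P_i\EE)$ with the one whose mixed curvature is
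$dm\wedge a_i-d\bar m\wedge\bar a_i$. At a general point of $C'$, we find
that $\Tr(-P_ia^*)$ and $-\bar a_i$ are cohomologous $(0,1)$-forms on $A_b$.
By \eqref{eq:du}, the first one is $m_i\,\delta_{dh(\psi')}\alpha_i$. Taking
constant representatives gives \eqref{eq:conj}.
\end{proof}

\subsection{Homogeneity}

\begin{proposition}\label{prop:homog}
For every $z\in C$, the bundle $\EE|_{\{z\}\times A_b}$ is an iterated
extension of line bundles in $\Pic^0(A)$.
\end{proposition}

\begin{proof}
Let $\Gamma\to A_b$ be any map from a smooth projective curve, and work on
$C'\times\Gamma$. Call the component in $H^1(C')\otimes H^1(\Gamma)$ of a
divisor class its \emph{mixed part}. By the Hodge index theorem, the
intersection form on mixed parts is negative definite. Let $y_i$ be the
mixed part of $c_1(\det P_i\EE)$.

The connection $\nabla+\theta+\theta^*$ is flat along $C'$, and has mixed
curvature $dm\wedge\psi+d\bar m\wedge\psi'$. So the trace of the square of
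its curvature has integral
\[
-2\int_\Gamma dm\wedge d\bar m\;\Omega(\psi,\psi')
=-2\int_\Gamma dm\wedge d\bar m\sum_i\frac1{m_i}\int_{C'}a_i\wedge(-\bar a_i).
\]
The equality follows from Lemmas \ref{lem:pair} and \ref{lem:harm}, since
$\Omega(\psi,\psi')$ depends only on $\xi$ and $dh(\psi')$. By Chern--Weil
theory, this says that
\begin{equation}\label{eq:ch}
2\ch_2(\EE)=\sum_i y_i^2/m_i .
\end{equation}

Take the Harder--Narasimhan filtration of $\EE$ on the generic fiber of
$C'\times\Gamma\to C'$. Refine it by generalized eigenspaces, and extend it
to a saturated filtration. The result is $\theta$-invariant. Let $G_j$ be
the graded pieces, $r_j$ their ranks, $\mu_1\ge\mu_2\ge\cdots$ their slopes
along $\Gamma$, $e_j$ their degrees along $C'$, and $x_j$ the mixed parts
of their first Chern classes. With
$\Delta_j=2r_jc_2(G_j)-(r_j-1)c_1(G_j)^2$, formula \eqref{eq:ch} becomes
\begin{equation}\label{eq:three}
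0=2\sum_je_j\mu_j
+\Bigl(\sum_j\frac{x_j^2}{r_j}-\sum_i\frac{y_i^2}{m_i}\Bigr)
-\sum_j\frac{\Delta_j}{r_j}.
\end{equation}

Each of the three terms is non-positive. For the first, the Higgs bundles
on $C'$ are stable, because the points of $A_b$ are dense. So the proper
partial sums of the $e_j$ are negative, and the total sum is zero.
Summation by parts gives $\sum e_j\mu_j\le0$, with equality only if all
$\mu_j$ are equal. For the second term, $y_i$ and $m_i$ are the sums of the
$x_j$ and $r_j$ belonging to $\alpha_i$, so the Cauchy--Schwarz inequality
applies. For the third, $\Delta_j\ge0$ by Bogomolov's inequality for the
nef fiber class \cite[Thm.~3.2]{La}.

Hence all $\mu_j$ and $\Delta_j$ vanish. Then $G_j$ is locally free and is
semistable on \emph{every} fiber $\{z\}\times\Gamma$. Otherwise its double
dual, or an elementary modification along a destabilizing quotient, would
have negative discriminant.

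So $\EE|_{\{z\}\times A_b}$ is semistable of degree zero on every curve,
that is, numerically flat. By \cite[Thm.~1.18]{DPS} it is an iterated
extension of unitary flat bundles. On an abelian variety these are sums of
line bundles in $\Pic^0$.
\end{proof}

\section{Proofs of the main results}\label{sect:pf}

\subsection{The Fourier transform}\label{subsec:fourier}

Laumon \cite{Lau} and Rothstein \cite{Ro} construct an equivalence $\FM$
from the derived category of $\mathcal D_T$-modules to that of
$\OO$-modules on $H_1$. Up to a shift, the derived fiber of $\FM(\cS)$ at
$L$ is the de Rham cohomology of $\cS\otimes L$.

The equivalence has a filtered version; see \cite{Lau,PSch}. Graded
modules over the Rees algebra of $\mathcal D_T$ correspond to equivariant
complexes on $H$. At $\lambda=0$ this is Mukai's transform between
$T\times B$ and $A\times B$. We use these functors relative to $X$. Their
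kernels do not depend on $X$, so they carry along connections in the
$X$-direction.

\begin{proposition}\label{prop:fourier}
There is a simple holonomic $\mathcal D_{X\times T}$-module $\cS$ such that
$\FM(\cS)\cong\EE$ over $X\times U$, with its connection, for a dense open
set $U\subset H_1$.
\end{proposition}

\begin{proof}
Consider the $\mathcal D_{X\times T}$-modules which have a good filtration
whose graded module is already coherent on $X\times T\times B$, with
support generically finite over $X\times B$. Call them \emph{admissible}.
Subquotients of admissible modules are admissible. Let $\ell(\cS)$ be the
length of the graded module over the generic point of $X\times B$.

Mukai's transform takes a sheaf of length $\ell$ to a vector bundle of rank
$\ell$. By semicontinuity from $\lambda=0$, the complex $\FM(\cS)$ is
generically a vector bundle of rank $\ell(\cS)$ in degree zero. Its
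cohomology sheaves are coherent and have connections along $X$, so this
holds on an open set of the form $X\times U$. In particular, $\ell$ is
additive, and $\FM$ is generically exact on admissible modules.

Extend $\EE$ by direct image to a reflexive equivariant sheaf with
$\lambda$-connection on $X\times H$, and apply the inverse transform. The
cohomology modules $\mathcal N^j$ are graded and bounded below. The
quotient $\mathcal N^j/\lambda\mathcal N^j$ embeds in the $j$-th cohomology
of the inverse Mukai transform of $\EE|_{\lambda=0}$. That sheaf is
coherent on $X\times T\times B$. By Proposition \ref{prop:homog}, over the
generic point of $X\times B$ it vanishes for all $j$ but one, for which it
has length $n$.

Setting $\lambda=1$ therefore gives admissible modules, all but one of
which have $\ell=0$. The remaining module $\mathcal N$ satisfies
$\FM(\mathcal N)\cong\EE$ generically.

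Let $\mathcal N'$ be the largest holonomic submodule of $\mathcal N$. By the
purity theorem of Gabber and Kashiwara \cite[App.~IV]{Bj}, no component of
the characteristic variety of $\mathcal N/\mathcal N'$ has dimension
$\dim X+k$. A component dominating $X\times B$ would have this dimension.
So $\ell(\mathcal N/\mathcal N')=0$.

Choose a simple subquotient $\cS$ of $\mathcal N'$ with $\ell(\cS)>0$. Then
$\FM(\cS)$ is generically a non-zero subquotient of $\EE$. As the members
of $\EE$ are irreducible, it equals $\EE$.
\end{proof}

\subsection{The dichotomy}\label{subsec:pfmain}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Suppose that \eqref{m1} fails. By Corollary \ref{cor:free}, the results of
Sections \ref{sect:free} and \ref{sect:univ} apply. Proposition
\ref{prop:product} describes the Dolbeault normalization. Lemma
\ref{lem:kappa} gives a holomorphic map $\Char(T)\to M$, $L\mapsto V_L$. It
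is the quotient by a finite subgroup, followed by the normalization map.

Let $\KK$ be the de Rham complex of the module $\cS$ from Proposition
\ref{prop:fourier}. It is a simple perverse sheaf. The de Rham functor
commutes with proper direct images, so
$V_L[\dim X]\cong Rp_*(\KK\otimes q^*L)$ for general $L$.

It remains to show that $L\mapsto V_L$ is algebraic. Replace $L$ by the
universal character, with coefficients in $\C[\pi_1(T)]$. The direct image
is constructible, so it is locally constant on a dense Zariski open subset
of $X$, whose fundamental group surjects onto $\pi$. Hence the trace of each
$\gamma\in\pi$ on $V_L$ is a rational function of $L$. It is also
holomorphic on $\Char(T)$, and is therefore regular.
\end{proof}

\subsection{Unitary points}\label{subsec:unitary}

\begin{proof}[Proof of Theorem \ref{thm:unitary}]
Suppose that \eqref{m1} fails, so that $M^\nu=A\times B$. The energy
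$\|\theta\|^2_{L^2(C)}$ is continuous on $M$. At fixed points of
$\C^\times$ it takes discrete values, given by degrees of Hodge bundles. So
it is constant on $A\times\{0\}$. As $M$ has a unitary point, all points of
$A\times\{0\}$ are unitary.

The element $-1\in\C^\times$ acts as $V\mapsto\overline V^{\,*}$. This is an
antiholomorphic algebraic involution of the Betti normalization, which is
a torus. Its fixed locus is thus a coset of a closed subgroup of real
dimension $2k$. Over $M^\circ$ this locus is $A\times\{0\}$, and that part
is dense in it. So the locus is compact, hence a coset of the maximal
compact subgroup.

It follows that the section of $H_1\to A$ given by the unitary connections
is real affine. Its $\dbar$ is therefore constant, and equal to $\kappa$.

Take $(E,0)\in M^\circ$. Its attracting set consists of Higgs fields on the
stable bundle $E$. It is a smooth cone, hence a linear space, which $h$
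identifies with $B$. Write $\theta_\eta$ for the field corresponding to
$\eta\in B$.

For $\xi\in\Lie A$, the calculation of Lemma \ref{lem:harm} at $(E,0)$ gives
$\psi=a$, and shows that $\dbar$ of the unitary section is $\psi'=-a^*$.
Hence $-a^*=\theta_\eta$, with $\eta=\kappa(\bar\xi)$. Since $\kappa$ is
bijective, we may choose $\xi$ so that $\eta$ is general.

The number $\Omega(\xi,\eta)$ is constant on $A\times B$. Compute it at
$(E,0)$, and also on the fiber over $b=\eta$. On that fiber
$\delta_\eta\alpha_i=\alpha_i$, so \eqref{eq:conj} gives
$a_i(\xi)=-m_i\bar\alpha_i$. By Lemma \ref{lem:pair},
\[
\int_{C'}\Tr(\theta_\eta^*\wedge\theta_\eta)
=\sum_im_i\int_{C'}\bar\alpha_i\wedge\alpha_i ,
\]
where the adjoint is taken in the flat unitary metric of $E$.

The squared norm of a matrix is at least the sum of the squared moduli of
its eigenvalues, with equality only for normal matrices. So $\theta_\eta$
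is normal along $C'$, and the flat metric is also the harmonic metric of
$(E,\theta_\eta)|_{C'}$. The projections $P_i$ are then holomorphic and
self-adjoint, and commute with $\theta_\eta$ and $\theta_\eta^*$. Hence they
are $D$-parallel, and the local system of $(E,\theta_\eta)$ is reducible on
$C'$. This is impossible, since it is dense by Corollary \ref{cor:fibers}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:germ}]
A dense representation close to $1$ lies on one of the finitely many
components $M$ through the trivial character. Theorem \ref{thm:unitary}
provides a map $f$ for each such $M$. The scalar monodromy on the general
fiber takes values in $\mu_n$. It is therefore constant on $M$, hence
trivial.

If $n=3$, then $Y_f$ is a curve, and the members of $M$ factor through the
orbifold fundamental group of the resolved fibration. A loop around a cone
point has finite order. So its trace is constant on $M$ and equal to $n$,
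and it acts trivially. Thus $\rho$ factors through $\pi_1(Y_f)$. This group
is non-abelian, so $Y_f$ has genus at least two and $f$ is a morphism.
\end{proof}

\section{Exceptional components}\label{sect:ex}

The examples come from the Riemann--Wirtinger integrals on an elliptic
curve; see \cite{MW,GP}. Twisting a family of covers by a varying character
is a construction of Simpson \cite{Si91}.

\subsection{An elliptic hypergeometric family}

Let $S$ be an elliptic curve with origin $o$ and tangent sheaf $\cT$. Let
$U$ be the set of functions $f\in H^0(S,\OO(no))$ which have leading
coefficient $1$ at $o$ and a reduced divisor of zeros $Z$. It is open in
the linear system $|no|\cong\mathbb P^{n-1}$.

The multivalued function $f^{1/n}$ defines a rank one local system
$\mathbb M$ on $S\setminus Z$. For a non-trivial unitary character $L$ of
$S$, the spaces $H^1(S\setminus Z,\mathbb M\otimes L)$ form a complex
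variation of Hodge structure $W_L$ on $U$, of rank $n$ and weight one.

\begin{lemma}\label{lem:rw}
The algebraic monodromy group of $W_L$ contains $\SL_n(\C)$, and its period
map is generically \'etale. Distinct $L$ give non-isomorphic local systems.
\end{lemma}

\begin{proof}
Deligne's extension of $\mathbb M\otimes L$ is
$\mathcal L=\OO((1-n)o)\otimes L$, with residues $(n-1)/n$. The Hodge pieces
are $H^0(\mathcal L\otimes\omega_S(Z))$ and $H^1(\mathcal L)$, of dimensions
$1$ and $n-1$. The first is spanned by a section with a single zero $y$,
where $\OO(y-o)\cong L$.

The derivative of the period map is multiplication by this section
\cite[Thm.~5.1.6]{LL}. It is thus the composite
\[
T_fU=\ker\bigl(H^1(\cT(-Z))\to H^1(\cT)\bigr)\subset H^1(\cT(-Z))
\longrightarrow H^1(\cT(y-Z)).
\]
The last arrow has a one-dimensional kernel. If $y\in Z$, this kernel lies
in $T_fU$. If $y\notin Z$, it maps isomorphically onto $H^1(\cT)$, because
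$H^0(\cT)=H^0(\cT(y))$. So the period map is \'etale exactly where
$f(y)\ne0$.

By semisimplicity and the theorem of the fixed part
\cite[\S1.11--1.13]{De}, the Higgs field and its adjoint take values in the
Lie algebra of the monodromy group. At a point where the period map is
\'etale, they generate $\mathfrak{sl}_n$.

An irreducible local system carries at most one variation of Hodge
structure, up to a shift \cite[\S1.13]{De}. So $W_L$ determines the divisor
$\{f(y)=0\}$, hence $y$ and $L$.
\end{proof}

\subsection{Passing to a projective manifold}

\begin{proof}[Proof of Theorem \ref{thm:ex}]
Fix $L_0$. Choose a general hyperplane $\Pi\subset|no|$; it misses the $n^2$
divisors supported at a single point. By the Lefschetz theorem,
$\pi_1(U\cap\Pi)\to\pi_1(U)$ is surjective. Let $\Pi'\to\Pi$ be a normal
crossing compactification of $U\cap\Pi$.

A small loop around a boundary divisor of $\Pi'$ has a power which acts, up
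to a root of unity, as a product of Dehn twists. These twists are about
disjoint circles in $S$, each bounding a disc that contains $j$ points of
$Z$, with $0<j<n$. The monodromy of $\mathbb M\otimes L$ on each circle is a
non-trivial $n$-th root of unity. By Mayer--Vietoris, the cohomology is the
direct sum of the cohomologies of the complementary pieces. The twists act
on each summand by roots of unity.

So the boundary monodromies of $W_L$ have finite orders, dividing a number
independent of $L$. The same holds for $\det W_L$ around the
components of the discriminant. These loops generate $H_1(U)$, so
$\det W_L$ has finite order and does not depend on $L$.

Kawamata's covering construction \cite[Prop.~4.1.12]{Laz}, followed by an
\'etale cover, gives a smooth projective $X$, finite over $\Pi'$, to which
all the $W_L$ extend with trivial determinant. Their monodromy groups
change only by finite index, so they are dense.

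Two dense representations that agree on a subgroup of finite index differ
by a character with values in $\mu_n$. By Lemma \ref{lem:rw}, the local
system $V=W_{L_0}$ on $X$ is therefore not rigid. Its period map is
generically immersive, so no curve through a general point has finite
monodromy. Hence $\sd(V)=\dim X=n-2$.
\end{proof}

\end{document}
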